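\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\E}{E}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\calS}{\mathcal S}
\newcommand{\Gn}{\mathbb G_n}
\newcommand{\one}{\mathbf 1}
\newcommand{\cut}{\mathrm{cut}}

\title{Calibrated and Efficient Cut Posteriors for Copula Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Inference about a copula can be protected from misspecified marginals by basing its
posterior on the ranks. We show that the existing cut posterior, which uses a pseudo
likelihood of the ranks, is not calibrated in general: under a correctly specified Gaussian
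copula its limiting coverage can be arbitrarily close to zero. We then prove a
Bernstein--von Mises theorem for the cut posterior that uses the exact rank likelihood. Its
credible intervals have the correct limiting coverage, and its mean is semiparametrically
efficient. The theorem holds in every dimension, for all continuous marginals, and for every
copula family that is identified and differentiable in quadratic mean with nonsingular
information. The copula need not be smooth in its arguments, or have a density. This answers
the question of whether rank-based estimators can be efficient in general copula models.
Under a standard smoothness condition the same conclusions hold for the extended rank
likelihood of ordinal and mixed data, and an example shows that they can fail without it.

\medskip\noindent
{\bf Keywords}: Bernstein--von Mises Theorem, Modular Inference, Rank Likelihood,
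Semiparametric Efficiency.
\end{abstract}

\section{Introduction}

A copula model has two components, the marginals and the copula, and an analyst often has
more confidence in one than in the other. Cutting feedback \citep{liu2009,plummer2015}
modifies the posterior so that the doubtful component cannot distort inference about the
trusted one. \citet{smith2023} brought this idea to copula models. To guard against
misspecified marginals they define a ``type~2'' cut posterior for the copula parameter
$\psi$ from a pseudo likelihood of the ranks, a construction that \citet{kock2026} extend to
partial cuts. Theorem~1 of \citet{smith2023} gives a normal limit for this posterior,
assuming a compact parameter space, a twice differentiable criterion, and bounds on
derivatives near the boundary of the unit cube. They conclude that it is asymptotically
calibrated when the copula is correct.

Ideally, a cut posterior would be calibrated, would lose nothing beyond the unavoidable cost
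of not knowing the marginals, and would need no more regularity than a parametric posterior.
We prove that all three properties hold when the pseudo likelihood is replaced by the exact
rank likelihood of \citet{hoff2007}. For continuous marginals, Theorem~\ref{thm:main} gives
a normal limit with the semiparametric efficient covariance matrix. It assumes only
differentiability in quadratic mean, identification, and a prior density that is positive
and continuous at the true value. The change of likelihood is needed, because
Proposition~\ref{prop:pl} shows that the calibration claim for the pseudo likelihood is
incorrect.

Local asymptotic normality of the rank likelihood was established for Gaussian copulas by
\citet{hoff2014}. They asked whether rank-based estimators can be efficient in general
copula models, and whether the maximum rank likelihood estimator is efficient in the
Gaussian case. \citet{segers2014} constructed an efficient rank-based estimator for Gaussian
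copulas. Both papers use the explicit form of the Gaussian efficient score. We instead
characterize the scores for the marginals of an arbitrary copula by an integration by parts
identity, and show that their orthogonal complement is exactly what the ranks can recover.
Theorem~\ref{thm:main} then answers the first question and Corollary~\ref{cor:mle} the
second.

When the marginals have atoms, the extended rank likelihood is not the likelihood of any
statistic, and a further argument is required. Theorem~\ref{thm:ties} establishes
calibration and efficiency for marginals with finitely many atoms, which include binary,
ordinal and zero-inflated continuous variables.

Section~\ref{sec:back} fixes notation. Section~\ref{sec:cont} treats continuous marginals
and Section~\ref{sec:ties} marginals with atoms. Section~\ref{sec:disc} discusses related
work and what remains open. The Appendix contains the assumptions and all proofs.

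\section{Background}\label{sec:back}

\subsection{Copula models}

Let $\{C_\psi:\psi\in\Psi\}$, $\Psi\subset\mathbb R^d$, be a family of $m$-dimensional
copulas, each identified with its probability measure on $[0,1]^m$. The copula family is
correctly specified, with true value $\psi_0$, and we write $C=C_{\psi_0}$. The data
$\D=\{y_{ij}\}$ are given by $y_{ij}=F_j^{-1}(U_{ij})$, where $U_1,\dots,U_n$ are
independent draws from $C$ and $F_1,\dots,F_m$ are the true marginals. The analyst has a
working model for the marginals with parameter $\theta$, which need not contain the truth.

Let $R$ be the $n\times m$ matrix of within-column ranks of $(U_{ij})$. If the marginals are
continuous, $R$ is also the matrix of ranks of the data. We write $P_\psi=C_\psi^n$ and
$P_0=P_{\psi_0}$, and both $\E$ and $o_p$ refer to $P_0$. A generic observation is
$Y=(F_j^{-1}(U^j))_{j\le m}$, where $U=(U^1,\dots,U^m)\sim C$. Let $L_0^2$ be the space of
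mean zero functions in $L^2(C)$, with inner product $\langle\cdot,\cdot\rangle$ and norm
$\|\cdot\|$. For $f\in L^2_0$ put $\Gn f=n^{-1/2}\sum_if(U_i)$. A family of distributions
$(Q_t)_{t\ge0}$ is a \emph{path with score} $f\in L_0^2$ if
\[
\int\Bigl(\sqrt{dQ_t}-\sqrt{dC}-\tfrac t2f\sqrt{dC}\Bigr)^2=o(t^2)
\quad\text{as }t\downarrow0 .
\]

\subsection{Cutting feedback with a pseudo likelihood}

A type~2 cut posterior has the form
\begin{equation}\label{eq:joint}
p_\cut(\psi,\theta\mid\D)=p_\cut(\psi\mid\D)\,p(\theta\mid\psi,\D),
\end{equation}
where the last factor is the conventional conditional posterior, and the first does not
involve the working model for the marginals. With prior density $p(\psi)$,
\citet{smith2023} take the first factor to be
\begin{equation}\label{eq:pl}
p_{\mathrm{PL}}(\psi\mid\D)\propto p(\psi)\prod_{i=1}^n
C_\psi\Bigl(\prod_{j=1}^m\Bigl(\frac{R_{ij}-1}{n+1},\frac{R_{ij}}{n+1}\Bigr]\Bigr).
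\end{equation}
This treats each $U_{ij}$ as known to within $1/(n+1)$, although a typical $U_{ij}$ differs
from its scaled rank by an amount of order $n^{-1/2}$.

\section{Cutting Feedback for Continuous Marginals}\label{sec:cont}

\subsection{Cut posterior specification}

Let $A(\D)$ be the set of arrays $u\in[0,1]^{n\times m}$ such that $u_{ij}<u_{i'j}$ whenever
$y_{ij}<y_{i'j}$. In \eqref{eq:joint} we use the posterior of \citet{hoff2007},
\begin{equation}\label{eq:cut}
p_\cut(\psi\mid\D)\propto p(\psi)L(\psi),\qquad L(\psi)=C_\psi^n\{A(\D)\}.
\end{equation}
For continuous marginals $L(\psi)$ is the probability of the observed ranks. The two modules
are then the distribution of the ranks and the conditional distribution of the data given
the ranks. It is not necessary to evaluate $L$. If $C_\psi$ has density $c_\psi$, then
\eqref{eq:cut} is the marginal in $\psi$ of the augmented density proportional to
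$p(\psi)\one\{u\in A(\D)\}\prod_ic_\psi(u_i)$, which can be sampled by Markov chain Monte
Carlo.

\subsection{Theoretical behavior of the cut posterior}

We first identify the directions in which the distribution of the data can move while its
copula stays fixed. For $s\in L_0^2$ let $H_j^s(x)=\E\{s(U)\one(U^j\le x)\}$. Define $\N$ to
be the set of $s\in L_0^2$ such that
\begin{equation}\label{eq:ibp}
\E\{s(U)g(U)\}+\sum_{j=1}^m\E\{H_j^s(U^j)\,\partial_jg(U)\}=0
\quad\text{for all }g\in C^\infty(\mathbb R^m).
\end{equation}
This is a closed linear subspace, and its definition involves no derivative of the copula.

\begin{lemma}\label{lem:tangent}
For any copula $C$ and any $s\in L_0^2$, the following are equivalent:
\begin{enumerate}
\item[(a)] $s$ is the score of a path whose members have continuous marginals and copula $C$;
\item[(b)] $s\in\N$;
\item[(c)] $s$ is orthogonal to every $f\in L_0^2$ for which $\Gn f$ equals a function of
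$R$ plus $o_p(1)$.
\end{enumerate}
\end{lemma}

Let $\dot\ell$ be the score of the copula family at $\psi_0$, and let
$\I=\E(\dot\ell\dot\ell^\top)$ be the information when the marginals are known. By
Lemma~\ref{lem:tangent}, $\N$ is the nuisance tangent space when they are unknown. The
efficient score $\ell_*$ is therefore the componentwise projection of $\dot\ell$ on
$\N^\perp$. Define
\begin{equation}\label{eq:eff}
\I_*=\E(\ell_*\ell_*^\top),\qquad
\widetilde\psi=\psi_0+n^{-1/2}\I_*^{-1}\Gn\ell_*,\qquad
\bar\psi=\int\psi\,p_\cut(\psi\mid\D)\,d\psi ,
\end{equation}
and let $\phi_N(\cdot\,;\mu,\Sigma)$ denote a normal density.

\begin{theorem}\label{thm:main}
Suppose that the marginals are continuous and that
Assumptions~\ref{as:dqm}--\ref{as:prior} in Appendix~\ref{app:as} hold. Then $\I_*$ is
positive definite, and:
\begin{enumerate}
\item[(i)] for each $h\in\mathbb R^d$,
\[
\log\{L(\psi_0+h/\sqrt n)/L(\psi_0)\}=h^\top\Gn\ell_*-\tfrac12h^\top\I_*h+o_p(1);
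\]
\item[(ii)]
$\displaystyle\int\bigl|p_\cut(\psi\mid\D)
-\phi_N\bigl(\psi;\widetilde\psi,(n\I_*)^{-1}\bigr)\bigr|\,d\psi=o_p(1)$;
\item[(iii)] if the prior has a finite mean, then
$\sqrt n(\bar\psi-\widetilde\psi)=o_p(1)$, and $\bar\psi$ is regular and efficient in the
semiparametric model with unknown marginals.
\end{enumerate}
\end{theorem}

The three assumptions are differentiability in quadratic mean at $\psi_0$ with $\I$
nonsingular, separation of $C_\psi$ from $C$ when $\psi$ is away from $\psi_0$, and
positivity and continuity of the prior density at $\psi_0$.

Since $\sqrt n(\widetilde\psi-\psi_0)\Rightarrow N(0,\I_*^{-1})$, the posterior and sampling
covariance matrices agree. By part~(ii), the equal-tailed $1-\alpha$ credible interval for
$a^\top\psi$, $a\ne0$, has endpoints
$a^\top\widetilde\psi\pm z_{\alpha/2}(a^\top\I_*^{-1}a/n)^{1/2}+o_p(n^{-1/2})$, where
$z_{\alpha/2}=\Phi^{-1}(1-\alpha/2)$. Its coverage therefore tends to $1-\alpha$, whatever
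the working model for the marginals. By part~(iii), no regular estimator based on the full
data has a smaller asymptotic variance than $\bar\psi$. With an additional moment condition,
the normal limit can also be centered at the maximizer of the rank likelihood.

\begin{corollary}\label{cor:mle}
Suppose that the marginals are continuous and that Assumptions~\ref{as:dqm}, \ref{as:id}
and~\ref{as:mom} hold. Then a maximizer $\widehat\psi$ of $L$ over the compact set $\Psi_1$
of Assumption~\ref{as:mom} satisfies $\sqrt n(\widehat\psi-\widetilde\psi)=o_p(1)$, and is
regular and efficient.
\end{corollary}

\subsection{Comparison with the pseudo likelihood}

\citet{smith2023} deduce calibration of \eqref{eq:pl} from an information matrix equality.
That equality does not hold in general, because replacing $U_i$ by ranks adds a term to the
variance of the score \citep{genest1995}. The next result gives the effect on coverage.

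\begin{proposition}\label{prop:pl}
Let $C_\psi$ be the Gaussian copula with all correlations equal to $\psi$, and let $\Psi$ be
a compact subinterval of $(-1/(m-1),1)$ with $\psi_0$ in its interior. Suppose that the
marginals are continuous, and that the prior density is continuous and positive on $\Psi$.
Then the coverage of the equal-tailed $1-\alpha$ credible interval from \eqref{eq:pl}
converges to
\[
2\Phi\Bigl(\frac{z_{\alpha/2}}{\sqrt{1+(m-1)\psi_0^2}}\Bigr)-1 .
\]
\end{proposition}

For $\psi_0=0.5$, a nominal 95\% interval has limiting coverage $0.92$ when $m=2$, $0.72$
when $m=10$, and $0.41$ when $m=50$. For every $\psi_0>0$ the limit tends to zero as $m$
grows. By Theorem~\ref{thm:main}, the interval from \eqref{eq:cut} has limiting coverage
$0.95$ in each case.

\section{Cutting Feedback for Marginals with Atoms}\label{sec:ties}

\subsection{Theoretical behavior of the cut posterior}

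Definition \eqref{eq:cut} still applies when there are ties, and $L$ is then the extended
rank likelihood. It is no longer the probability of the observed ranks, because the sizes of
the tied groups are random, with a distribution that depends on the marginals.

Let $\calS$ be the subspace of $\N^\perp$ consisting of functions of $Y$. In this section
$\ell_*$ is the projection of $\dot\ell$ on $\calS$, and $\I_*$ and $\widetilde\psi$ are
defined from it by \eqref{eq:eff}. For continuous marginals $\calS=\N^\perp$, so the two
definitions agree.

\begin{theorem}\label{thm:ties}
Suppose that each marginal has finitely many atoms, and that
Assumptions~\ref{as:dqm}--\ref{as:prior} and~\ref{as:smooth} in Appendix~\ref{app:as} hold.
Then $\I_*$ is positive definite, and conclusions (i)--(iii) of Theorem~\ref{thm:main} hold.
\end{theorem}

The number, locations and masses of the atoms need not be known, and a marginal may have
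both a discrete and a continuous part. Assumption~\ref{as:smooth} bounds the first
derivatives of the true copula density, and holds for the common parametric families.

\subsection{The role of smoothness}

Since Theorem~\ref{thm:main} needs no smoothness, one might expect
Assumptions~\ref{as:dqm}--\ref{as:prior} to suffice for all marginals. This is false even
for binary data.

\begin{proposition}\label{prop:fail}
Let $m=2$ and $c_\psi(u)=1+\psi\,\sigma(u_1)\sigma(u_2)$, where
$\sigma(x)=\operatorname{sign}(\frac12-x)$. Take a uniform prior on $\Psi=[0,\frac34]$,
$\psi_0=\frac12$, and Bernoulli$(\frac12)$ marginals. Then
Assumptions~\ref{as:dqm}--\ref{as:prior} hold, but the total variation distance from
$p_\cut(\psi\mid\D)$ to the set of normal distributions is bounded away from zero in
probability.
\end{proposition}

Thus continuity of the marginals cannot be dropped from Theorem~\ref{thm:main}, and
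Assumption~\ref{as:smooth} cannot be dropped from Theorem~\ref{thm:ties}.

\section{Discussion}\label{sec:disc}

With the exact rank likelihood, cutting feedback from the marginals costs no more,
asymptotically, than leaving them unspecified. Table~\ref{tab:sum} compares this with the
alternatives. A pseudo likelihood posterior can be recalibrated by a sandwich adjustment, as
in \citet{aich2026}, but it remains centered at the pseudo likelihood estimator. That
estimator is usually inefficient \citep{genest2002}, and its relative efficiency can be as
low as 20\% in Gaussian models \citep{segers2014}. The sieve estimator of \citet{chen2006}
is efficient for smooth copulas, but it is not rank-based and it requires tuning.

\begin{table}[htbp]
\centering
\caption{Asymptotic Properties when the Copula is Correctly Specified}\label{tab:sum}
\begin{tabular}{llcc}
\toprule
Likelihood for $\psi$ & Marginals & Calibrated & Efficient\\
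\midrule
Pseudo likelihood & continuous & $\times$ & $\times$\\
Sandwich-adjusted pseudo likelihood & continuous & $\checkmark$ & $\times$\\
Rank likelihood (Theorem~\ref{thm:main}) & continuous & $\checkmark$ & $\checkmark$\\
Extended rank likelihood (Theorem~\ref{thm:ties}) & finitely many atoms
& $\checkmark$ & $\checkmark$\\
\bottomrule
\end{tabular}

\smallskip
{\small A cross means that the property fails for some smooth copula families.}
\end{table}

For posteriors of the form \eqref{eq:cut}, \citet{murray2013} and \citet{feldman2026} prove
consistency at prior-almost every parameter value in particular models. \citet{nazari2026}
derive a normal limit for Gaussian graphical models from the expansion of \citet{hoff2014}.
For transformation regression, \citet{bickel1997} show that the ranks lose no information
when the response is continuous. \citet{hoff2026} prove efficiency of the extended rank
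posterior mean for a binary response, and anticipate the same for other ordinal responses.
Theorem~\ref{thm:ties} is a copula counterpart of that expectation. The general connection
between invariance and semiparametric efficiency is developed by \citet{hallin2003}.

Several cases remain open. Theorem~\ref{thm:ties} does not cover infinitely many atoms, so
unbounded counts must first be top-coded at a fixed value. The observations are independent
and the dimension is fixed. Unlike the normal limit in \citet{smith2023}, our results do not
describe the posterior when the copula is also misspecified. Finally, they concern the exact
cut posterior, and a variational approximation to it need not inherit its calibration.

\appendix

\section{Assumptions}\label{app:as}

\subsection{Maintained assumptions}

Throughout, $\Psi$ is a Borel set and $\psi\mapsto C_\psi(u)$ is measurable. Let $G_j$ be the
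closure of the range of $F_j$, and $G=\prod_jG_j$. For continuous marginals $G=[0,1]^m$ and
$\E(\dot\ell\mid Y)=\dot\ell$. The Euclidean norm is written $|\cdot|$.

\begin{assumption}\label{as:dqm}
The point $\psi_0$ is interior to $\Psi$, and there is $\dot\ell\in(L_0^2)^d$ such that
\[
\int\Bigl(\sqrt{dC_{\psi_0+h}}-\sqrt{dC}-\tfrac12h^\top\dot\ell\sqrt{dC}\Bigr)^2=o(|h|^2)
\quad\text{as }h\to0 .
\]
The covariance matrix of $\E(\dot\ell\mid Y)$ is nonsingular.
\end{assumption}

\begin{assumption}\label{as:id}
For each $\varepsilon>0$,
$\inf_{|\psi-\psi_0|\ge\varepsilon}\sup_{u\in G}|C_\psi(u)-C(u)|>0$.
\end{assumption}

\begin{assumption}\label{as:prior}
The prior is proper, with a Lebesgue density that is continuous and positive at $\psi_0$.
\end{assumption}

The next assumption is used only for Corollary~\ref{cor:mle}, and the last only for
Theorem~\ref{thm:ties}.

\begin{assumption}\label{as:mom}
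There are a compact neighborhood $\Psi_1$ of $\psi_0$ and an open set $\Psi_2$, with
$\Psi_1\subset\Psi_2\subset\Psi$, such that on $\Psi_2$ the copulas have positive densities
$c_\psi(u)$ that are continuously differentiable in $\psi$. For some $q>\max(d,2)$,
$\sup_{\psi\in\Psi_2}\int|\nabla_\psi\log c_\psi|^q\,dC_\psi<\infty$.
\end{assumption}

\begin{assumption}\label{as:smooth}
The copula $C$ has a positive, continuously differentiable density $c$ on $(0,1)^m$. For
some constant $K$, each $j$ and almost every $x$,
$\E[\{\partial_j\log c(U)\}^2\mid U^j=x]\le K\{x(1-x)\}^{-2}$.
\end{assumption}

\subsection{Discussion of the assumptions}

Assumptions~\ref{as:dqm} and~\ref{as:prior} are those of the parametric Bernstein--von Mises
theorem \citep[Theorem~10.1]{vdv1998}, and Assumption~\ref{as:id} takes the place of its
testing condition. For continuous marginals Assumption~\ref{as:id} is necessary for
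uniformly consistent rank tests to exist, since uniform convergence of copulas implies
convergence of the distribution of $R$ for each $n$. It holds if $\Psi$ is compact and the
parametrization is continuous and one-to-one. It also holds if $\psi$ is a continuous
function of pairwise rank correlations, as for the Gaussian, Clayton, Gumbel and Frank
families.

Singular components are allowed. For example, the Cuadras--Aug\'e copula
$\min(u_1,u_2)\max(u_1,u_2)^{1-\psi}$ has density $(1-\psi)\max(u_1,u_2)^{-\psi}$ off the
diagonal and mass $\psi x^{1-\psi}dx$ on it. Theorem~\ref{thm:main} applies to it for
$0<\psi_0<1$.

Assumption~\ref{as:mom} holds for continuously differentiable families of nonsingular
Gaussian copulas, whose scores are quadratic in the normal scores. Bounds of the type in
Assumption~\ref{as:smooth} are standard in the study of copula tangent spaces
\citep[Section~4.7]{bkrw1993}, and \citet[Section~2.3]{segers2014} verify this one for
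Gaussian copulas. For the Student $t$ copula, the Clayton copula with positive parameter,
and the bivariate Gumbel and Frank copulas, differentiation gives the pointwise bound
$|\partial_j\log c(u)|\le K/\{u_j(1-u_j)\}$.

\section{Proofs: Continuous Marginals}\label{app:cont}

Below, $K$ denotes a constant that may change from line to line. We use three standard facts
about a path $Q_t$ with score $f$, writing $Q^{(n)}=Q_{1/\sqrt n}^n$.
\begin{enumerate}
\item[(F1)] $\log(dQ^{(n)}/dP_0)=\Gn f-\|f\|^2/2+o_p(1)$, and $Q^{(n)}$ and $P_0$ are mutually
contiguous. Under $Q^{(n)}$, $\Gn g\Rightarrow N(\langle f,g\rangle,\|g\|^2)$ for
$g\in L_0^2$ \citep[Lemma~25.14 and Chapter~6]{vdv1998}.
\item[(F2)] The image of the path under a fixed measurable map $\Gamma$ is differentiable in
quadratic mean, with score $\E(f\mid\Gamma)$ \citep[Proposition~A.5.5]{bkrw1993}.
\item[(F3)] If $\widetilde Q_t$ is a path with score $\tilde f$, then
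$\limsup_nd_{\mathrm{TV}}(Q^{(n)},\widetilde Q^{(n)})\le\|f-\tilde f\|/2$. This holds because
$d_{\mathrm{TV}}\le d_H$, and $d_H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ is subadditive over
products.
\end{enumerate}
Assumption~\ref{as:dqm} and the Cauchy--Schwarz inequality give, uniformly in $u$,
\begin{equation}\label{eq:cdf}
C_{\psi_0+h}(u)-C(u)=h^\top\E\{\dot\ell\,\one(U\le u)\}+o(|h|).
\end{equation}
All copulas have the same marginals, so $H_j^{h^\top\dot\ell}=0$ for all $h$ and $j$.

\subsection{Preliminary lemmas}

Let $\mathbb F_n$ be the empirical distribution function of $U_1,\dots,U_n$, with marginals
$\mathbb F_{nj}$, and let $R_i$ be row $i$ of $R$.

\begin{lemma}\label{lem:rank}
If $f\in\N^\perp$, then $\Gn f-\E(\Gn f\mid R)\to0$ in mean square.
\end{lemma}

\begin{proof}
For $g\in C^\infty(\mathbb R^m)$ put
\[
W_j(x)=\E[\partial_jg(U)\{\one(x\le U^j)-U^j\}],\qquad
\tilde g(u)=g(u)-\E g(U)+\sum_jW_j(u_j).
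\]
Then $\tilde g\in L_0^2$, and by Fubini's theorem $\langle s,\tilde g\rangle$ is the left side
of \eqref{eq:ibp}. Hence the functions $\tilde g$ form a dense subspace of $\N^\perp$.

We now use the usual linearization of a rank statistic, as in \citet{genest1995}. Since
$R_{ij}/n=\mathbb F_{nj}(U_{ij})$, Taylor's theorem gives
\[
n^{-1/2}\sum_i\{g(R_i/n)-\E g(U)\}=\Gn\tilde g+n^{-3/2}\sum_{i,i'}\eta(U_i,U_{i'})
+O\Bigl(\sqrt n\max_j\sup_{x\in[0,1]}|\mathbb F_{nj}(x)-x|^2\Bigr),
\]
where $\eta(u,v)=\sum_j[\partial_jg(u)\{\one(v_j\le u_j)-u_j\}-W_j(v_j)]$. The kernel $\eta$
is bounded and has mean zero in each argument, so the second term has mean square $O(1/n)$.
So does the third, by the Dvoretzky--Kiefer--Wolfowitz inequality. The left side is a
function of $R$, which proves the lemma for $f=\tilde g$. The general case follows because
$\E(\Gn f-\Gn\tilde g)^2=\|f-\tilde g\|^2$ for every $n$.
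\end{proof}

The next lemma is the main step. It turns the identity \eqref{eq:ibp} into a change of
marginals. We write $T_\#Q$ for the image of a measure $Q$ under a map $T$.

\begin{lemma}\label{lem:flow}
Let $s\in\N$. There are strictly increasing maps $T_{j,t}:[0,1]\to[0,1]$ such that, with
$T_t(u)=(T_{j,t}(u_j))_{j\le m}$, the following holds. If $Q_t$ is any path with score $f$,
then $(T_t)_\#Q_t$ is a path with score $f+s$. If the $H_j^s$ are smooth, $T_{j,t}$ can be
taken to be the flow of $\dot x=-H_j^s(x)$.
\end{lemma}

\begin{proof}
Write $H_j=H_j^s$. It vanishes outside $(0,1)$, and
$|H_j(x)-H_j(y)|\le\|s\||x-y|^{1/2}$. We omit the index $j$ when working in one coordinate.

\emph{Step 1: a monotone flow.} If $H(x)=0$, set $T_t(x)=x$. On a component interval $J$ of
$\{H\ne0\}$, let $\chi$ be an antiderivative of $1/H$. For $x\in J$ set
$T_t(x)=\chi^{-1}(\chi(x)-t)$ as long as this is defined. Afterwards, leave $T_t(x)$ at the
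endpoint of $J$ that it has reached.

The map $T_t$ is nondecreasing. For every $x$, the function $t\mapsto T_t(x)$ is continuously
differentiable with derivative $-H(T_t(x))$, so $|T_t(x)-x|\le t\|s\|$. On each $J$, the map
$T_t$ is continuously differentiable in $x$, with $H(x)T_t'(x)=H(T_t(x))$. Consequently, for
smooth $g$ the function $\gamma=g\circ T_t$ has locally bounded variation, and
\begin{equation}\label{eq:meas}
H\,d\gamma=(Hg')\circ T_t\;dx
\end{equation}
as measures on $\mathbb R$. Both sides vanish on $\{H=0\}$.

\emph{Step 2: evolution of $\mu_t=(T_t)_\#C$.} We use a commutator estimate of the kind
employed by \citet{diperna1989}. Let $\omega_\varepsilon$ be a smooth probability density
supported on $[-\varepsilon,\varepsilon]$, $\varepsilon<1$, and let
$\gamma^\varepsilon=\omega_\varepsilon*\gamma$. Then
\[
H(x)(\gamma^\varepsilon)'(x)-\{\omega_\varepsilon*(H\,d\gamma)\}(x)
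=\int\omega_\varepsilon(x-y)\{H(x)-H(y)\}\,d\gamma(y).
\]
The norm of the right side in $L^1[0,1]$ is at most
$\|s\|\varepsilon^{1/2}|d\gamma|([-1,2])$. By \eqref{eq:meas}, it follows that
$H(\gamma^\varepsilon)'\to(Hg')\circ T_t$ in $L^1[0,1]$. Also $\gamma^\varepsilon\to\gamma$
boundedly and almost everywhere on $[0,1]$.

Now let $g(u)=\prod_jg_j(u_j)$ with each $g_j$ smooth, and apply \eqref{eq:ibp} to
$\prod_j\gamma_j^\varepsilon(u_j)$. Because each $U^j$ is uniform, these one-dimensional
limits allow us to let $\varepsilon\to0$, whatever the joint distribution of $U$. We obtain
\[
\E\{s(U)g(T_tU)\}=-\sum_j\E\{H_j(T_{j,t}U^j)\,(\partial_jg)(T_tU)\}=\frac d{dt}\E g(T_tU).
\]
Therefore
\begin{equation}\label{eq:evol}
\int g\,d(\mu_t-C)=\int_0^t\E\{s(U)g(T_rU)\}\,dr .
\end{equation}
Each side is the integral of $g$ against a finite signed measure on the cube, and smooth
products determine such measures. So \eqref{eq:evol} holds for all bounded Borel $g$.

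\emph{Step 3: $\mu_t$ is a path with score $s$.} For a Borel set $A$, let $a(r)=\mu_r(A)$ and
$e_A(r)=\E\{s(U)^2\one_A(T_rU)\}$. By \eqref{eq:evol}, $a$ is absolutely continuous with
$|a'|\le(a\,e_A)^{1/2}$. Differentiating $(a+\delta)^{1/2}$, applying the Cauchy--Schwarz
inequality and letting $\delta\downarrow0$ gives
\[
\bigl\{\sqrt{\mu_t(A)}-\sqrt{C(A)}\bigr\}^2\le\frac t4\int_0^te_A(r)\,dr .
\]
Sum this over a finite partition and take the supremum over partitions. The result is
$d_H^2(\mu_t,C)\le t^2\|s\|^2/4$.

Let $p_t$ and $p_0$ be densities of $\mu_t$ and $C$ with respect to $\mu_t+C$, and put
$\xi_t=(\sqrt{p_t}-\sqrt{p_0})/t$, so that $\int\xi_t^2\le\|s\|^2/4$. For continuous $g$,
\eqref{eq:evol} gives
\[
2\int\xi_t\,g\sqrt{p_0}=\frac1t\int g\,d(\mu_t-C)-t\int g\,\xi_t^2
\longrightarrow\langle s,g\rangle .
\]
By the bound on $\int\xi_t^2$, the convergence $2\int\xi_tg\sqrt{p_0}\to\langle s,g\rangle$
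extends to all $g\in L^2(C)$. Taking $g=s$, we find
\[
\int\bigl(\xi_t-\tfrac12s\sqrt{p_0}\bigr)^2
\le\tfrac12\|s\|^2-\int\xi_t\,s\sqrt{p_0}\longrightarrow0 .
\]

\emph{Step 4: strict monotonicity.} If $H$ is smooth, $T_t$ is already strictly increasing.
In general, the intervals on which $T_{j,t}$ is constant are mapped to a countable set $S$.
Since $C(u_j\in S)=0$, Step~3 gives $\mu_t(u_j\in S)=o(t^2)$. The closures of these intervals
can therefore be covered by a relatively open set $O\subset[0,1]$ of measure $o(t^2)$. On
each component of $O$, replace $T_{j,t}$ by the linear interpolant of its values at the two
endpoints.

These two values differ. Otherwise the closure of the component would lie in $O$, so the
component would be $[0,1]$, whereas $T_{j,t}$ fixes $0$ and $1$. The new map is thus
nondecreasing and has no interval of constancy. It is still within $t\|s\|$ of the identity.
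The change alters $\mu_t$ by $o(t^2)$ in total variation, and hence by $o(t)$ in $d_H$, so
the conclusion of Step~3 is preserved. From now on $T_t$ and $\mu_t$ refer to the new maps.

\emph{Step 5: a general path.} Let $g\in L_0^2$ be continuous, and let $dQ_t^g=(1+tg)\,dC$.
Then $(T_t)_\#Q_t^g$ has density $1+t\,g\circ T_t^{-1}$ with respect to $\mu_t$. Since
$g\circ T_t^{-1}-g\to0$ uniformly on the range of $T_t$, this is a path with score $g+s$.
Taking images does not increase $d_H$, so
\[
d_H\{(T_t)_\#Q_t,(T_t)_\#Q_t^g\}\le d_H(Q_t,Q_t^g)=t\|f-g\|/2+o(t).
\]
As $\|f-g\|$ can be made arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tangent}]
Lemma~\ref{lem:flow} with $Q_t=C$ shows that (b) implies (a). Suppose (a) holds, and that
$\delta_n(R)=\Gn f+o_p(1)$. Then $\delta_n(R)$ has the same distribution under $Q^{(n)}$ as
under $P_0$. By (F1) its two limits are normal with means $\langle f,s\rangle$ and $0$, which
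gives (c). Finally, (c) and Lemma~\ref{lem:rank} imply $s\perp\N^\perp$, which is (b).
\end{proof}

The following is a version of an argument of \citet{lecam1988} and \citet{bickel1997}; see
also \citet[Theorem~2.1]{hoff2014}.

\begin{lemma}\label{lem:lr}
Let $Q_t$ be a path with score $f$. Let $S_n$ be a finite-valued statistic such that
$\Gn f=\delta_n+o_p(1)$, where $\delta_n$ is a function of $S_n$. Let $\nu_n$ be a
distribution within $o(1)$ in total variation of that of $S_n$ under $Q^{(n)}$, and let
$\rho_n$ be the likelihood ratio of $\nu_n$ to the distribution of $S_n$ under $P_0$. Then,
with $V_n=\exp(\delta_n-\|f\|^2/2)$,
\[
\rho_n-V_n=o_p(1)\qquad\text{and}\qquad\E(\rho_n-V_n)_+\to0 .
\]
\end{lemma}

\begin{proof}
Replacing $\nu_n$ by the distribution of $S_n$ under $Q^{(n)}$ changes $\rho_n$ by $o(1)$ in
$L^1(P_0)$, so assume they are equal. By (F1), $\Lambda_n=dQ^{(n)}/dP_0=V_n+o_p(1)$. For each
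$M$, bounded convergence gives
$\rho_n\ge\E(\Lambda_n\wedge M\mid S_n)=V_n\wedge M+o_p(1)$. Since $V_n$ is tight,
$(V_n-\rho_n)_+=o_p(1)$. Thus $\rho_n\wedge V_n$ converges in distribution to a lognormal
variable with mean one, and $\liminf\E(\rho_n\wedge V_n)\ge1$. As $\E\rho_n\le1$, we get
$\E(\rho_n-V_n)_+=\E\rho_n-\E(\rho_n\wedge V_n)\to0$.
\end{proof}

The last lemma adapts Le Cam's proof of the Bernstein--von Mises theorem. It is stated so as
to cover ties as well. Let $\widehat C_n(u)=n^{-1}\sum_i\one(R_i\le nu)$. Let $S_n$ be a
function of $R$ that determines $\widehat C_n$ on a nonrandom set
$G^{(n)}\subset\{0,1/n,\dots,1\}^m$, and suppose that
\begin{equation}\label{eq:grid}
\sup_{a\in G}\operatorname{dist}(a,G^{(n)})=O(n^{-1/2}).
\end{equation}
Let $\rho_n(h)$ be the likelihood ratio of $S_n$ for $\psi_0+h/\sqrt n$ against $\psi_0$, and
let $\pi_n(h)=p(\psi_0+h/\sqrt n)/p(\psi_0)$. Both are set to zero when
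$\psi_0+h/\sqrt n\notin\Psi$.

\begin{lemma}\label{lem:post}
Let Assumptions~\ref{as:dqm}--\ref{as:prior} hold, let $\I_*$ be positive definite, and let
$V_n(h)=\exp(h^\top\Delta_n-h^\top\I_*h/2)$ with $\Delta_n=\Gn\ell_*+o_p(1)$. Suppose that for
each $h$,
\begin{equation}\label{eq:lan}
\rho_n(h)-V_n(h)=o_p(1)\qquad\text{and}\qquad\E\{\rho_n(h)-V_n(h)\}_+\to0 .
\end{equation}
Then for $\beta=0$, and also for $\beta=1$ if the prior has a finite mean,
\begin{equation}\label{eq:L1}
\int(1+|h|)^\beta\,|\rho_n(h)\pi_n(h)-V_n(h)|\,dh=o_p(1).
\end{equation}
\end{lemma}

\begin{proof}
Fix $B$ and $M$. By \eqref{eq:lan}, $\E\{|\rho_n(h)-V_n(h)|\one(|\Delta_n|\le B)\}\to0$ for
each $h$. For $|h|\le M$ this expectation is at most $1+e^{BM}$. Dominated convergence and
tightness of $\Delta_n$ give
\begin{equation}\label{eq:local}
\int_{|h|\le M}|\rho_n-V_n|\,dh=o_p(1).
\end{equation}
Also $\pi_n\to1$ uniformly on $\{|h|\le M\}$. It remains to control the region $|h|>M$.

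The events $\{U\le u\}$, $u\in G$, include all events $\{Y\le y\}$. By
Assumption~\ref{as:dqm}, the map
$h\mapsto\sup_{u\in G}|h^\top\E\{\dot\ell\,\one(U\le u)\}|$ is therefore a norm. With
\eqref{eq:cdf} and Assumption~\ref{as:id}, this gives $\kappa>0$ such that
\[
\sup_{u\in G}|C_\psi(u)-C(u)|\ge\kappa\min(|\psi-\psi_0|,1)\quad\text{for all }\psi\in\Psi .
\]
Copulas are uniformly Lipschitz. So by \eqref{eq:grid}, for $\psi=\psi_0+h/\sqrt n$ there is
$u\in G^{(n)}$ with
$\sqrt n|C_\psi(u)-C(u)|\ge\kappa\min(|h|,\sqrt n)-K$.

The sets $\{i:R_{ij}\le nu_j\}$ and $\{i:U_{ij}\le u_j\}$ are nested, so at every grid point
\[
|\widehat C_n(u)-\mathbb F_n(u)|\le\sum_j|\mathbb F_{nj}(u_j)-u_j| .
\]
By Donsker's theorem, $D_n=\sqrt n\max_{G^{(n)}}|\widehat C_n-C|$ is tight under $P_0$. By
Hoeffding's inequality,
$P_\psi\{\sqrt n|\widehat C_n(u)-C_\psi(u)|\ge x\}\le2(m+1)e^{-2x^2/(m+1)^2}$ for $x>0$. Apply
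this at the point $u$ found above. Since $D_n$ is a function of $S_n$, there are constants
$K_B$ and $\kappa'>0$ such that
\begin{equation}\label{eq:tail}
\E\{\rho_n(h)\one(D_n\le B)\}\le P_\psi(D_n\le B)\le K_B\,e^{-\kappa'\min(|h|^2,n)} .
\end{equation}
Choose $\delta\in(0,1)$ so that $\pi_n(h)\le2$ for $|h|\le\delta\sqrt n$. Then
\[
\E\Bigl\{\one(D_n\le B)\int_{|h|>M}(1+|h|)^\beta\rho_n\pi_n\,dh\Bigr\}
\le2K_B\int_{|h|>M}(1+|h|)^\beta e^{-\kappa'|h|^2}dh
+O\bigl(n^{(d+\beta)/2}e^{-\kappa'\delta^2n}\bigr).
\]
On $\{|\Delta_n|\le B\}$, the integral of $(1+|h|)^\beta V_n$ over $|h|>M$ is uniformly small
for large $M$. Let $n$, then $M$, then $B$ tend to infinity.
\end{proof}

\subsection{Proofs of results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $h^\top\ell_*=0$, then $h^\top\dot\ell\in\N$. Since $H_j^{h^\top\dot\ell}=0$, identity
\eqref{eq:ibp} says that $h^\top\dot\ell$ is orthogonal to all smooth functions. So
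$h^\top\dot\ell=0$ and $h=0$. Hence $\I_*$ is positive definite.

By Lemma~\ref{lem:rank}, $\Delta_n=\E(\Gn\ell_*\mid R)=\Gn\ell_*+o_p(1)$. Fix $h$, and apply
Lemma~\ref{lem:flow} with $s=h^\top(\ell_*-\dot\ell)\in\N$. The path
$Q_t=(T_t)_\#C_{\psi_0+th}$ has score $h^\top\ell_*$. The map $T_t$ preserves ranks, so $R$ has
the same distribution under $Q^{(n)}$ as under $P_{\psi_0+h/\sqrt n}$. Lemma~\ref{lem:lr} with
$S_n=R$ gives \eqref{eq:lan}, and hence (i).

Lemma~\ref{lem:post}, with $G^{(n)}$ the full grid, now gives \eqref{eq:L1}. The posterior
density of $h=\sqrt n(\psi-\psi_0)$ is proportional to $\rho_n\pi_n$. The function $V_n$ is
proportional to $\phi_N(h;\I_*^{-1}\Delta_n,\I_*^{-1})$, and
$\int V_n\,dh\ge(2\pi)^{d/2}(\det\I_*)^{-1/2}$. Normalizing in \eqref{eq:L1} gives (ii) when
$\beta=0$, and $\sqrt n(\bar\psi-\widetilde\psi)=o_p(1)$ when $\beta=1$.

Since $\E(\ell_*\dot\ell^\top)=\I_*$, (F1) shows that
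$\sqrt n(\bar\psi-\psi_0)-h\Rightarrow N(0,\I_*^{-1})$ under $P_{\psi_0+h/\sqrt n}$. The
distribution of $\bar\psi$ is the same for all continuous marginals, so $\bar\psi$ is regular.
The images of the paths $Q_t$ under $(F_1^{-1},\dots,F_m^{-1})$ lie in the semiparametric
model, with parameters $\psi_0+th$ and scores $h^\top\ell_*$. By the convolution theorem
\citep[Theorem~25.20]{vdv1998}, the limit distribution of every regular estimator is
$N(0,\I_*^{-1})$ convolved with some other distribution. Thus $\bar\psi$ is efficient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mle}]
We use moment bounds for a root of the likelihood ratio, following \citet{ih1981}. Relations
\eqref{eq:lan}, \eqref{eq:local} and \eqref{eq:tail} do not involve the prior, so they hold
with $S_n=R$.

By Assumption~\ref{as:mom} and the theorems of Scheff\'e and Vitali, the map
$\psi\mapsto c_\psi\in L^1$ is continuously differentiable on $\Psi_2$. Hence so is $L$, and
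$\nabla\log L(\psi)=\E_\psi\{\sum_i\nabla_\psi\log c_\psi(U_i)\mid R\}$. Put
$X_n=\rho_n^{1/q}$, so that $\E X_n(h)^q\le1$. For $\psi=\psi_0+h/\sqrt n\in\Psi_2$, the Jensen
and Marcinkiewicz--Zygmund inequalities give
\[
\E|\nabla X_n(h)|^q\le q^{-q}\E_\psi\Bigl|n^{-1/2}\sum_i\nabla_\psi\log c_\psi(U_i)\Bigr|^q\le K .
\]
Since $q>d$, on a unit cube $\mathcal Q$ we have the Gagliardo--Nirenberg inequality
\[
\sup_{\mathcal Q}|X|\le K\|X\|_{L^q(\mathcal Q)}^{1-d/q}\|X\|_{W^{1,q}(\mathcal Q)}^{d/q}.
\]
Apply it to $X=X_n-V_n^{1/q}$, noting that $|X|^q\le|\rho_n-V_n|$. By \eqref{eq:local},
$\rho_n-V_n\to0$ in probability uniformly on compact sets. Applying it to $X_n$ and using
H\"older's inequality gives
\[
\E\Bigl\{\one(D_n\le B)\sup_{\mathcal Q}\rho_n\Bigr\}
\le K\Bigl[\int_{\mathcal Q}\E\{\rho_n(h)\one(D_n\le B)\}\,dh\Bigr]^{1-d/q}.
\]
Sum this over the lattice cubes that meet $\{h\in\sqrt n(\Psi_1-\psi_0):|h|>M\}$. On these
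cubes $|h|=O(\sqrt n)$, so by \eqref{eq:tail} the sum tends to zero as $M\to\infty$, uniformly
in large $n$. Since $\rho_n(0)=1$, the maximizer $\sqrt n(\widehat\psi-\psi_0)$ is tight. By
uniform convergence on compact sets, it is within $o_p(1)$ of $\I_*^{-1}\Delta_n$, the
maximizer of $V_n$. Regularity and efficiency follow as for $\bar\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pl}]
Work with the normal scores $z_j=\Phi^{-1}(u_j)$. Put $\lambda_1=1+(m-1)\psi$,
$\lambda_2=1-\psi$, $A_1=(\sum_jz_j)^2/m$ and $A_2=|z|^2-A_1$. Under $C_\psi$, the variables
$A_1\sim\lambda_1\chi_1^2$ and $A_2\sim\lambda_2\chi^2_{m-1}$ are independent. The score and
information are
\[
\dot\ell_\psi(z)=\frac{(m-1)(A_1-\lambda_1)}{2\lambda_1^2}
-\frac{A_2-(m-1)\lambda_2}{2\lambda_2^2},\qquad
\I(\psi)=\frac{m(m-1)\{1+(m-1)\psi^2\}}{2\lambda_1^2\lambda_2^2}.
\]
Let $\zeta_k=\Phi^{-1}\{k/(n+1)\}$ and $\hat z_{ij}=\zeta_{R_{ij}}$. Let $\hat r$ be the average
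of the sample correlations between distinct columns of $(\hat z_{ij})$. Comparison with an
integral gives $v_n=n^{-1}\sum_{k=1}^n\zeta_k^2=1+O(n^{-1}\log n)$. The averages of
$A_1(\hat z_i)$ and $A_2(\hat z_i)$ are $v_n\{1+(m-1)\hat r\}$ and $v_n(m-1)(1-\hat r)$.
Therefore, uniformly on $\Psi$,
\begin{equation}\label{eq:plscore}
\sum_i\dot\ell_\psi(\hat z_i)=n\I(\psi)(\hat r-\psi)+O(\log n).
\end{equation}

Let $M_n(\psi)$ be the logarithm of the product in \eqref{eq:pl}, and let
$B_i=\prod_j(\zeta_{R_{ij}-1},\zeta_{R_{ij}}]$. Then
$M_n'(\psi)=\sum_i\E_\psi\{\dot\ell_\psi(Z)\mid Z\in B_i\}$. We claim that this differs from
\eqref{eq:plscore} by $O(\log n)$. If row $i$ has no rank equal to one, then
$|z|\le K\sqrt{\log n}$ on $B_i$. Its contribution to the difference is at most
$K\sqrt{\log n}\sum_j(\zeta_{R_{ij}}-\zeta_{R_{ij}-1})$, and summing over such rows gives at
most $Km\sqrt{\log n}\,(\zeta_n-\zeta_1)=O(\log n)$. There are at most $m$ other rows. For
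these, $B_i$ contains a cube of side $1/(n+1)$ with vertex $\hat z_i$, so
$P_\psi(Z\in B_i)\ge n^{-K}$. For a small fixed $\varepsilon>0$, Jensen's inequality gives
\[
\E_\psi(|Z|^2\mid Z\in B_i)
\le\varepsilon^{-1}\log\bigl\{\E_\psi e^{\varepsilon|Z|^2}/P_\psi(Z\in B_i)\bigr\}=O(\log n),
\]
which proves the claim.

By \citet[Theorem~3.1]{klaassen1997}, the normal scores correlation of columns $j$ and $j'$ is
asymptotically linear, with influence function $z_jz_{j'}-\psi_0(z_j^2+z_{j'}^2)/2$. The
average of these functions is $\lambda_2A_1/m-\lambda_1A_2/\{m(m-1)\}$, evaluated at $\psi_0$.
So $\sqrt n(\hat r-\psi_0)\Rightarrow N(0,v)$ with $v=2\lambda_1^2\lambda_2^2/\{m(m-1)\}$. In
particular $\hat r\in\Psi$ with probability tending to one, and then
\[
M_n(\hat r+h/\sqrt n)-M_n(\hat r)
=-\int_0^hx\,\I(\hat r+x/\sqrt n)\,dx+O(|h|n^{-1/2}\log n).
\]
As $\I$ is continuous and bounded away from zero, dominated convergence shows that the
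posterior of $\sqrt n(\psi-\hat r)$ converges in total variation, in probability, to
$N\{0,1/\I(\psi_0)\}$. The result follows from $v\,\I(\psi_0)=1+(m-1)\psi_0^2$.
\end{proof}

\section{Proofs: Marginals with Atoms}\label{app:ties}

We first treat the sizes of the tied groups as fixed, so that $L$ is a true likelihood. We
then transfer the result to the observed sizes.

Call $(F_j(y-),F_j(y))$ a \emph{gap} of marginal $j$ if $y$ is an atom of $F_j$. List the
distinct endpoints of gaps that lie in $(0,1)$, marginal by marginal, as
$\tau=(\tau_1,\dots,\tau_b)$, where $\tau_l$ belongs to marginal $j(l)$. Let
$N_l=\#\{i:U_{i,j(l)}\le\tau_l\}$.

Let $k\in\{0,\dots,n\}^b$ be ordered like $\tau$ within each marginal. Define $R^k$ from $R$ by
merging, for each gap $(\tau_l,\tau_{l'})$, the ranks $k_l+1,\dots,k_{l'}$ of that column into
one tied group. For gap endpoints $0$ and $1$ the integers $0$ and $n$ are used. If $L^k$ is
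the likelihood of the statistic $R^k$ for fixed $k$, then $L=L^N$ almost surely.

Call a nonrandom sequence $k=k^{(n)}$ \emph{admissible} if $k=n\tau+O(\sqrt n)$. The statistic
$R^k$ determines $\widehat C_n$ on the set $G^{(n)}$ of grid points that do not split a tied
group. If $k$ is admissible, this set satisfies \eqref{eq:grid}.

\subsection{Preliminary lemmas}

The hypotheses of Theorem~\ref{thm:ties} are in force throughout this subsection. By
Assumption~\ref{as:smooth}, $\int|\partial_jc(x,u_{-j})|\,du_{-j}\le K/\{x(1-x)\}$ for almost
every $x$. So $x\mapsto c(x,\cdot)\in L^1$ is continuous on $(0,1)$, and $\partial_jC$ exists
and is continuous on $\{u:0<u_j<1\}$. Put
\[
f_a(u)=\one(u\le a)-C(a)-\sum_j\partial_jC(a)\{\one(u_j\le a_j)-a_j\},
\]
where terms with $a_j\in\{0,1\}$ are zero. The map $a\mapsto f_a\in L_0^2$ is continuous. Under
this continuity condition on $\partial_jC$, Proposition~3.1 of \citet{segers2012} states that
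\begin{equation}\label{eq:segers}
\sqrt n\{\widehat C_n(a)-C(a)\}=\Gn f_a+o_p(1)\quad\text{uniformly in }a\in[0,1]^m .
\end{equation}

\begin{lemma}\label{lem:decomp}
(a) Let $H_1,\dots,H_m$ be absolutely continuous on $[0,1]$, with $H_j(0)=H_j(1)=0$ and
$H_j'\in L^2[0,1]$. Then $s_H(u)=\sum_j\{H_j'(u_j)+H_j(u_j)\,\partial_j\log c(u)\}$ belongs to
$\N$, and $H_j^{s_H}=H_j$.

(b) The space $\calS$ is the closed span of $\{f_a:a\in G\}$. If $v\in L_0^2$ is orthogonal to
$\calS$ and $H_j=H_j^v$, then $\E(v-s_H\mid Y)=0$.
\end{lemma}

\begin{proof}
By Assumption~\ref{as:smooth} and Hardy's inequality, $\|s_H\|^2\le K\sum_j\int(H_j')^2$. We
have $s_Hc=\sum_j\partial_j(H_jc)$. If the $H_j$ are smooth with compact support in $(0,1)$,
integrating the $j$th term over $u_j$ gives
\[
\E(s_Hg)=-\sum_j\E\{H_j(U^j)\,\partial_jg(U)\},\qquad
\E\{s_H\one(U\le a)\}=\sum_j\partial_jC(a)H_j(a_j),
\]
for smooth $g$ and all $a$. Both identities extend to general $H$ by approximation. The second
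gives $\E s_H=0$ and $H_j^{s_H}=H_j$, and the first is then \eqref{eq:ibp}. This proves (a).

For $a\in G$, $f_a$ is almost surely a function of $Y$. It is orthogonal to $\N$ by
\eqref{eq:segers} and Lemma~\ref{lem:tangent}, so $f_a\in\calS$. Now let $v\in L_0^2$ be
orthogonal to all these $f_a$, and let $H_j=H_j^v$. Then
\[
\E\{v\one(U\le a)\}=\sum_j\partial_jC(a)H_j(a_j)=\E\{s_H\one(U\le a)\}\quad\text{for all }a\in G .
\]
Hence $\E(v-s_H\mid Y)=0$. Both $s_H$ and $v-s_H$ are then orthogonal to $\calS$, and so is
$v$. This proves (b).
\end{proof}

\begin{lemma}\label{lem:fixed}
If $k$ is admissible, then \eqref{eq:lan} holds for $S_n=R^k$, with some
$\Delta_n=\Gn\ell_*+o_p(1)$.
\end{lemma}

\begin{proof}
For $a\in G$, apply \eqref{eq:segers} at a nearest point of $G^{(n)}$. This shows that
$\Gn f_a$ is a function of $R^k$ plus $o_p(1)$. By a diagonal argument, the functions with this
property form a closed subspace of $L_0^2$. By Lemma~\ref{lem:decomp}, there is therefore a
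function $\Delta_n$ of $R^k$ with $\Delta_n=\Gn\ell_*+o_p(1)$.

Fix $h$ and put $f=h^\top\ell_*$. By Lemma~\ref{lem:decomp}, $h^\top\dot\ell=f+s+w$ with
$s\in\N$ and $\E(w\mid Y)=0$. Lemma~\ref{lem:flow}, applied to $-s$, gives a path
$\widetilde Q_t$ with score $f+w$, continuous marginals and copula $C_{\psi_0+th}$. Let
$dQ_t\propto(1+tf/2)^2dC$, which has score $f$. By Lemma~\ref{lem:lr}, it suffices to show that
the total variation distance $d_n$ between the distributions of $R^k$ under $Q^{(n)}$ and
$\widetilde Q^{(n)}$ tends to zero.

Let $\Gamma_\varepsilon(u)$ be obtained from $u$ by moving each coordinate that lies in a gap,
at distance more than $\varepsilon$ from its endpoints, to the midpoint of that gap. Fix a
small $\varepsilon>0$. With probability tending to one, every moved coordinate has its rank in
the tied group belonging to its gap. This holds under $P_0$ by the law of large numbers, and
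under $Q^{(n)}$ and $\widetilde Q^{(n)}$ by contiguity. On this event $R^k$ can be computed
from $\Gamma_\varepsilon(U_1),\dots,\Gamma_\varepsilon(U_n)$. By (F2) and (F3),
\[
\limsup_nd_n\le\|\E(w\mid\Gamma_\varepsilon)\|/2 .
\]
Now $\Gamma_0(U)$ is almost surely a function of $Y$. So for every measurable $g$ with
$|g|\le1$,
\[
|\E\{w\,g(\Gamma_\varepsilon)\}|=|\E[w\{g(\Gamma_\varepsilon)-g(\Gamma_0)\}]|
\le2\E\{|w|\one(\Gamma_\varepsilon\ne\Gamma_0)\},
\]
and the right side tends to zero with $\varepsilon$. Thus $\E(w\mid\Gamma_\varepsilon)\to0$ in
$L^1$. The convergence also holds in $L^2$, because the squares are dominated by the uniformly
integrable family $\E(w^2\mid\Gamma_\varepsilon)$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $E_n$ be sets such that $P_0\{(k,R)\in E_n\}\to0$ for every admissible sequence $k$. Then
$P_0\{(N,R)\in E_n\}\to0$.
\end{lemma}

\begin{proof}
Fix $M>1$, and let $\eta_n$ be the maximum of $P_0\{(k,R)\in E_n\}$ over all $k$ with
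$\max_l|k_l-n\tau_l|\le M\sqrt n$. By hypothesis $\eta_n\to0$.

For $x\in[0,1]^b$, let $N_l(x)=\#\{i:U_{i,j(l)}\le\tau_l+x_l/\sqrt n\}$. Let $\Omega_n(x)$ be
the event that, for each $l$, we have $|N_l(x)-n\tau_l|\le M\sqrt n$ and the spacing of column
$j(l)$ that contains $\tau_l+x_l/\sqrt n$ has length at most $M/n$. A longer spacing leaves
empty one of the two intervals of length $M/(2n)$ adjacent to this point. Together with
Chebyshev's inequality, this gives
$P_0\{\Omega_n(x)^c\}\le b\{(M-1)^{-2}+2e^{-M/2}\}$ for large $n$.

For a given sample and a given $k$, the set of $x$ for which $N(x)=k$ and $\Omega_n(x)$ occurs
lies in a box with sides at most $M/\sqrt n$. By Fubini's theorem,
\[
\int_{[0,1]^b}P_0\{(N(x),R)\in E_n\}\,dx
\le b\{(M-1)^{-2}+2e^{-M/2}\}+(2M\sqrt n+1)^b\Bigl(\frac M{\sqrt n}\Bigr)^b\eta_n .
\]
As $M$ is arbitrary, the left side tends to zero. So every subsequence has a further
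subsequence along which $P_0\{(N(x),R)\in E_n\}\to0$ for some fixed $x$.

For this $x$, choose smooth $H_j$ with compact support in $(0,1)$ such that $H_{j(l)}=x_l$ near
$\tau_l$. By Lemmas~\ref{lem:decomp} and~\ref{lem:flow}, the flow $T_t$ generated by $-H$ gives
a path $Q_t=(T_t)_\#C$ with score $s_H$. For small $t$ we have
$T_{j(l),t}(\tau_l+tx_l)=\tau_l$. Hence, for large $n$, the distribution of $(N,R)$ under
$Q^{(n)}$ is that of $(N(x),R)$ under $P_0$. Since $P_0$ is contiguous to $Q^{(n)}$, we have
$P_0\{(N,R)\in E_n\}\to0$ along the further subsequence. This proves the lemma.
\end{proof}

\subsection{Proofs of results}

\begin{proof}[Proof of Theorem~\ref{thm:ties}]
If $h^\top\ell_*=0$, then Lemma~\ref{lem:decomp}(b) applies to $v=h^\top\dot\ell$, for which
$H_j^v=0$. It gives $\E(h^\top\dot\ell\mid Y)=0$, so $h=0$. Hence $\I_*$ is positive definite.

By Lemmas~\ref{lem:fixed} and~\ref{lem:post}, for every admissible $k$ the likelihood ratio of
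$R^k$ satisfies \eqref{eq:L1} and the first part of \eqref{eq:lan}. These statements are
unaffected if $\Delta_n$ changes by $o_p(1)$. Since $\calS\subset\N^\perp$,
Lemma~\ref{lem:rank} allows us to take $\Delta_n=\E(\Gn\ell_*\mid R)$. The left sides of both
statements are then functions of $(k,R)$. Apply Lemma~\ref{lem:transfer} to the sets on which
they exceed $\varepsilon$ in absolute value. This shows that both statements hold for $L=L^N$.
Conclusions (i) and (ii), and the expansion of $\bar\psi$, follow as in
Theorem~\ref{thm:main}.

To prove regularity, consider distribution functions
$C_{\psi_0+th}(F_{1,t}(y_1),\dots,F_{m,t}(y_m))$ that start from the true one and are
differentiable in quadratic mean at $t=0$, with score $g(Y)$. Differentiate at $t=0$, using
\eqref{eq:cdf}. With $a_j=F_j(y_j)$, this gives
\[
\E\{g\one(U\le a)\}=h^\top\E\{\dot\ell\,\one(U\le a)\}+\sum_j\partial_jC(a)H_j^g(a_j).
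\]
Here a coordinate with $a_j\in\{0,1\}$ moves by $o(t)$, and so contributes nothing. The
identity says that $g-h^\top\dot\ell$ is orthogonal to $f_a$. By continuity this holds for all
$a\in G$, so Lemma~\ref{lem:decomp} gives $\E(\ell_*g)=\I_*h$. Regularity follows from (F1).

Finally, take the path $\widetilde Q_t$ in the proof of Lemma~\ref{lem:fixed}. Its image under
$(F_1^{-1},\dots,F_m^{-1})$ lies in the model and has parameter $\psi_0+th$. By (F2) its score
is $\E(f+w\mid Y)=h^\top\ell_*$. Efficiency follows from the convolution theorem as before.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
The score is a nonconstant function of $Y$, and $C_\psi(\frac12,\frac12)=(1+\psi)/4$, so the
assumptions hold. For $a,a'\in\{0,1\}$, let $n_{aa'}$ be the cell counts and $p^0_{aa'}$ the true
cell probabilities. Let $p_{aa'}(\psi,t)$ be the $C_\psi$-probabilities of the four rectangles
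determined by $t\in(0,1)^2$. Thus $p_{00}=t_1t_2+\psi J(t)$, where
$J(t)=\prod_j\min(t_j,1-t_j)$.

As \citet{hoff2026} do for binary regression, condition on the largest latent value $t_j$
among the observations with $y_{ij}=0$. Summing over the observations that attain these two
maxima gives $L(\psi)=\int w_n\prod p_{aa'}^{n_{aa'}}\,dt$, where
\[
w_n=\Bigl(\sum_an_{0a}\,\partial_{t_1}\log p_{0a}\Bigr)
\Bigl(\sum_an_{a0}\,\partial_{t_2}\log p_{a0}\Bigr)
+n_{00}\,\partial_{t_1}\partial_{t_2}\log p_{00}.
\]
The derivatives $\partial_{t_1}p_{00}$ and $\partial_{t_1}p_{01}$ are nonnegative and sum to
one, and likewise for $\partial_{t_2}p_{00}$ and $\partial_{t_2}p_{10}$.

Consider any sequence of data sets along which $W_n=\sqrt n(n_{aa'}/n-p^0_{aa'})_{a,a'}$
converges. The map $(\psi,t)\mapsto p$ is one-to-one, has Jacobian $J(t)$, and its image
contains a neighborhood of $p^0$ in the simplex. The induced posterior of $p$ therefore has
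density proportional to $w_n/(n^2J)$ on this image, relative to the Dirichlet$(n_{aa'}+1)$
distribution. This factor tends to $4$ uniformly on $\{|p-p^0|\le n^{-1/3}\}$, and is
everywhere at most $K\prod p_{aa'}^{-4}$. The complement of that set has vanishing probability
under both the Dirichlet$(n_{aa'}+1)$ and Dirichlet$(n_{aa'}-3)$ distributions, whose
normalizing constants have a bounded ratio. So the posterior of $p$ is within $o(1)$ of the
former in total variation. In particular, $\sqrt n(p-p^0)$ has a normal limit with the
multinomial covariance matrix.

Put $\xi_0=p_{00}+p_{11}-p_{01}-p_{10}$ and $\xi_j=2t_j-1$ for $j=1,2$. Then
\[
\psi=\frac{\xi_0-\xi_1\xi_2}{(1-|\xi_1|)(1-|\xi_2|)} .
\]
Hence the posterior of $\sqrt n(\psi-\psi_0)$ converges weakly to the distribution of
$Z_0+\psi_0(|Z_1|+|Z_2|)$. Here $(Z_0,Z_1,Z_2)$ is normal, with the covariance matrix of
$(\sigma(U^1)\sigma(U^2),\sigma(U^1),\sigma(U^2))$. The first of these variables is
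uncorrelated with the others, so $Z_0$ is independent of $(Z_1,Z_2)$. By Cram\'er's
decomposition theorem, the limit is not normal. Weak limits of normal distributions are normal,
so the distance in the proposition cannot tend to zero along this sequence. Since $W_n$ is
tight, the result follows.
\end{proof}

\end{document}
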